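\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\def\hat{\widehat}

\title{Minimax optimal self-tuning PCA for contaminated elliptical distributions in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Principal component analysis (PCA) of an elliptical distribution depends only on the shape of its scatter matrix. We study the estimation of this shape from $n$ observations in $\mathbb{R}^p$ when a proportion $\pi$ of them comes from an arbitrary distribution. The semiparametric PCA of Hung, Huang and Eguchi is Fisher consistent if the outliers avoid a neighborhood of the center. Known polynomial-time guarantees without that condition lose a factor $\log(1/\pi)$. In this article, we construct a polynomial-time estimator whose error in relative Frobenius norm is $O(\pi+p/\sqrt n)$, for $\pi$ below a universal constant and $n\gtrsim p^2$. It needs no condition on the outliers, the radial law or the eigenvalues, and it does not use the value of $\pi$. The rate is minimax optimal, even when the outliers do avoid the center. For Gaussian data, the result answers, in Huber's model, an open question of Diakonikolas et al.\ (2018). We also reach every $\pi<1/2$ in polynomial time when $n$ exceeds a fixed power of $p$, and give a statistical query lower bound indicating that $n\asymp p^2$ is not enough once $\pi\ge1/3$.
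\end{abstract}

\section{Introduction}

This article concerns PCA for elliptical data mixed with arbitrary outliers. A distribution $F$ on $\mathbb{R}^p$, $p\ge2$, is elliptical if it is the law of
\begin{equation}\label{elliptical}
X=\mu_0+R\,V_0^{1/2}U,
\end{equation}
where $V_0$ is positive definite, $U$ is uniform on the unit sphere, and $R>0$ is independent of $U$. This covers all densities of the form $(\det V_0)^{-1/2}\psi\{(x-\mu_0)^\top V_0^{-1}(x-\mu_0)\}$. We observe an iid sample $X_1,\dots,X_n$ from Huber's model
\begin{equation}\label{FH}
(1-\pi)F+\pi H,
\end{equation}
with $H$ arbitrary. The targets of PCA are the eigenvectors and eigenvalue ratios of $V_0$. They depend only on the {\it shape} of $V_0$, that is, on $V_0$ up to a positive factor. Write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm. We measure error by
\[
\Delta(V,V')=\big|\log (V^{-1/2}V'V^{-1/2})\big|,\qquad V,V'\ \text{rescaled to determinant one}.
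\]
This is an affine invariant metric on shapes (Bhatia, 2007, Chapter 6). For nearby shapes it is equivalent to the relative Frobenius error $|V^{-1/2}V'V^{-1/2}-I|$.

Without contamination, Tyler's M-estimator (TME) (Tyler, 1987) estimates the shape at the Gaussian rate for every radial law (Franks and Moitra, 2020; Lau and Ramachandran, 2025). A proportion $1/p$ of outliers, however, can break it down (D\"umbgen and Tyler, 2005). Hung, Huang and Eguchi (2022) proposed a re-weighted TME, called semiparametric PCA (SPPCA). They call $F$ {\it centrally separable} from $H$ if $H$ puts no mass on some ellipsoid $\{x:(x-\mu_0)^\top V_0^{-1}(x-\mu_0)<a\}$ with $a>0$. Their Theorem~6 shows that under this condition, all small multiples of $V_0$ solve the population estimating equations. It gives no error bound for a finite sample, and it does not cover outliers that overlap the center.

For arbitrary $H$, Chen, Gao and Ren (2018) obtained minimax rates in operator norm by maximizing a matrix depth, and asked whether minimax rates can be reached in polynomial time. For Gaussian $F$, filtering gives relative Frobenius error $O\{\pi\log(1/\pi)\}$ in polynomial time (Diakonikolas et al., 2019). Diakonikolas et al.\ (2018) reduced the error to $O(\pi)$ for additive contamination, in time ${\rm poly}\{n,(1/\pi)^{O(\log^4(1/\pi))}\}$, and posed a polynomial dependence on $1/\pi$ as an open problem. Fast methods with error $O(\pi)$ are known for the mean and for regression (Diakonikolas, Kane, Pensia and Pittas, 2023). The recent Frobenius bound of Ozminkowski, Jiang and Neykov (2026) for constrained Gaussian covariances under adversarial corruption still has the term $\pi\log(1/\pi)$.

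The closest result for general elliptical distributions is due to Novikov (2025). His polynomial-time estimator has relative Frobenius error $O\{\pi\log(1/\pi)\}$, provided that
\[
\tr V_0/\|V_0\|\gtrsim\log p,\qquad \pi\gtrsim(\log p)/\sqrt p,\qquad n\gtrsim p^2(\log p)^5/\pi^2 .
\]
It allows an adversary who may also delete inliers, which is a stronger model than \eqref{FH}.

Our aim is to attain the exact minimax rate under \eqref{FH} with a polynomial-time method. The results have the following features.
\begin{itemize}
\item[(a)] The error is $O(\pi+p/\sqrt n)$ for all $F$ and $H$, when $\pi$ is below a universal constant and $n\gtrsim p^2$. There is no logarithmic factor, no separability condition and no restriction on $V_0$ (Theorem~\ref{thm.main}). To our knowledge this is new even for Gaussian $F$.
\item[(b)] The estimator is self-tuning. It uses neither $\pi$ nor the confidence level.
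\item[(c)] The rate cannot be improved, even under central separability. In fact, that condition does not identify the shape (Theorem~\ref{thm.lower}).
\item[(d)] A second polynomial-time estimator attains the rate on the whole range $\pi<1/2$, once $n$ exceeds a fixed power of $p$ (Theorem~\ref{thm.half}). Theorem~\ref{thm.sq} gives evidence that this power must exceed two.
\end{itemize}

Section~2 develops the estimator and states its properties. Section~3 treats contamination up to one half, and Section~4 discusses what remains open. The proofs are collected in the Appendix. Throughout, $c$ and $C$ denote positive universal constants that may change from line to line.

\section{Methodology}

\subsection{Reduction to directions}

Let $Q_V$ be the law of $g/|g|$ for $g\sim N(0,V)$, and let $\sigma=Q_I$ be the uniform law on the sphere. Following D\"umbgen (1998), we remove the center by taking differences. Put $m=\lfloor n/4\rfloor$ and $Y_i=X_{2i}-X_{2i-1}$ for $i\le 2m$, replacing a zero difference by a fixed unit vector. If both observations come from $F$, then $V_0^{-1/2}Y_i$ is spherical and almost surely nonzero. The directions $Y_i/|Y_i|$ are therefore iid from
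\begin{equation}\label{directions}
(1-\varepsilon)Q_{V_0}+\varepsilon H',\qquad \varepsilon=1-(1-\pi)^2\le2\pi,
\end{equation}
for some $H'$. Neither $\mu_0$ nor the law of $R$ appears in $Q_{V_0}$.

Let $\cT$ be the space of symmetric $p\times p$ matrices with trace zero, under the Frobenius inner product. We identify it with $\mathbb{R}^D$, $D=(p-1)(p+2)/2$, and write $a^{\otimes2}$ for the outer product of a vector with itself. For a unit vector $u$, define
\[
q(u)=c_p\,(uu^\top-I/p)\in\cT,\qquad c_p=\sqrt{p(p+2)/2},\qquad \beta=p/(2c_p)\in[1/2,1].
\]
Under $\sigma$, the vector $q$ has mean zero and identity covariance, and $|q|^2=D$. TME solves the equation $\sum_iq(u_i)=0$ in the whitened directions $u_i$.

\subsection{A pilot estimator}

The first stage is a gradient descent on the log-likelihood behind TME, with a robust estimate of the gradient, in the spirit of Prasad et al.\ (2020). The gradient need only be accurate relative to its own size, and this is why no condition on $V_0$ is required. Here $\eta$ and $\omega$ are small universal constants, fixed in the Appendix.

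\medskip\hrule\smallskip\noindent{\bf Algorithm 1.} Pilot estimator\smallskip\hrule
\begin{enumerate}
\item Start from $V=I$.
\item Set $x_i=q(V^{-1/2}Y_i/|V^{-1/2}Y_i|)$ for $i\le m$. Minimize $\|m^{-1}\sum_iv_ix_i^{\otimes2}\|$, up to additive error $1$, over $v\in[0,1]^m$ with $\sum_iv_i\ge(1-\eta)m$. This is a semidefinite program. Put $\hat q=m^{-1}\sum_iv_ix_i$.
\item If $|\hat q|\le\omega$, output $V_1=V$. Otherwise replace $V$ by $V^{1/2}\exp\{\omega\hat q/(4p|\hat q|)\}V^{1/2}$ and return to Step 2.
\end{enumerate}
\hrule\medskip

\subsection{Self-tuning refinement}

Let $\hat P$ be the empirical law of the directions of $V_1^{-1/2}Y_i$, $m<i\le2m$. For $\Theta\in\cT$ with $\|\Theta\|<1$, write $P_\Theta=Q_{(I-\Theta)^{-1}}$. Like SPPCA, the second stage uses an exponential weight, but the weight acts on $q(u)$ and its matrix is learned from the data. For a positive semidefinite $D\times D$ matrix $M$, set
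\[
w_M(u)=\exp\{-\ip{q(u)}{Mq(u)}\}.
\]
Given a current value $\Theta$, we compare the data with the fitted model under the {\it same} weight:
\begin{equation}\label{sG}
s(M)=\int w_M\,q\;d(\hat P-P_\Theta),\qquad G(M)=\int w_M\,q^{\otimes2}\,d(\hat P-P_\Theta).
\end{equation}

The subtraction is the main point. A usual filter can afford to remove only an $O(\pi)$ fraction of the inliers, and the tails of $q$ then cost a logarithm. In \eqref{sG} the effect of the weight on the inliers cancels, so a small {\it constant} fraction of them may be removed. Moreover, outliers can only add a positive semidefinite term to $G(M)$, so a bound on its largest eigenvalue controls their effect on $s(M)$. The use of additivity, and of a rough fit to obtain a better one, goes back to Diakonikolas et al.\ (2018), whose method also needs an exhaustive search in a low-dimensional subspace. No such search is needed here.

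Let $K$ be a large universal constant, put $\delta_j=16\omega\,2^{-j}$, and let $J$ be the first $j\ge0$ with $\delta_j<m^{-1/2}$.

\medskip\hrule\smallskip\noindent{\bf Algorithm 2.} Refinement\smallskip\hrule
\begin{enumerate}
\item Set $\Theta_0=0$. For $j=0,\dots,J-1$, carry out Steps 2 and 3 with $\Theta=\Theta_j$ and $\lambda=K\delta_j$.
\item Start from $M=0$. While $\tr M\le1/2$ and $G(M)$ has largest eigenvalue above $\lambda$, add $(\lambda/D^2)a^{\otimes2}$ to $M$, where $a$ is a corresponding unit eigenvector.
\item Let $\Theta_{j+1}-\Theta_j$ be the projection of $s(M)/\beta$ onto the ball $\{A\in\cT:|A|\le\delta_j\}$.
\item Output $\hat V=V_1^{1/2}(I-\Theta_J)^{-1}V_1^{1/2}$.
\end{enumerate}
\hrule\medskip

The projection in Step 3 provides the tuning. Each round halves the error bound until it reaches the unknown noise level, and all later rounds together move the estimate by at most a multiple of that level. The idea is related to Lepski's method and to Jain, Orlitsky and Ravindrakumar (2022).

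\begin{remark}\label{rmk.mc}
The integrals under the known law $P_\Theta$ are needed only to accuracy $m^{-1/2}$, in Euclidean norm for $s$ and in operator norm for $G$. When $D<m$, the integrands have entries bounded by $m$. By Hoeffding's inequality, $m^6$ fresh simulated points per evaluation then give this accuracy, with failure probability at most $4m^2e^{-m/2}$. Running time is counted in real arithmetic, with spectral decompositions and Gaussian draws as primitives.
\end{remark}

\subsection{Convergence rate}

\begin{theorem}[robustness to arbitrary contamination]\label{thm.main}
There are universal constants $\pi_0>0$ and $C$ with the following property. Let $F$ be any distribution of the form \eqref{elliptical}, let $H$ be arbitrary, and let $\pi\le\pi_0$. For every $t\ge0$ with $n\ge C(p^2+t)$, with probability at least $1-e^{-t}$,
\[
\Delta(\hat V,V_0)\le C\left(\pi+\sqrt{\frac{p^2+t}{n}}\right),
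\]
and Algorithms 1--2 use at most $n^C(1+\log\kappa)$ operations, where $\kappa$ is the condition number of $V_0$.
\end{theorem}

The bound passes to PCA through the relative eigenvalue gap alone. Rescale $V_0$ and $\hat V$ to determinant one. Let $\lambda_j$ and $\hat\lambda_j$ be their decreasing eigenvalues, and let $\Gamma_k$ and $\hat\Gamma_k$ hold their leading $k$ eigenvectors.

\begin{corollary}[eigenvalues and eigenvectors]\label{cor.pca}
Write $\Delta=\Delta(\hat V,V_0)$ and $g_k=\log(\lambda_k/\lambda_{k+1})$. Then $|\log(\hat\lambda_j/\lambda_j)|\le\Delta$ for all $j$. If $g_k>0$ and $\Delta\le\min(1,g_k/2)$, then $|(I-\hat\Gamma_k\hat\Gamma_k^\top)\Gamma_k|\le4\Delta/g_k$.
\end{corollary}

For Gaussian data the scale can be recovered as well.

\begin{corollary}[Gaussian covariance]\label{cor.gauss}
Let $F=N(\mu_0,\Sigma)$. There is an estimator $\hat\Sigma$ for which Theorem~\ref{thm.main} holds, with other universal constants, when $\Delta(\hat V,V_0)$ is replaced by $|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I|$ or by the total variation distance between $N(0,\hat\Sigma)$ and $N(0,\Sigma)$.
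\end{corollary}

Thus $O(p^2/\pi^2)$ observations and time polynomial in $p$, $1/\pi$ and $\log\kappa$ give error $O(\pi)$. This answers the question of Diakonikolas et al.\ (2018) for Huber's model. Their own formulation also lets the outliers depend on the realized inliers, which we do not treat.

\subsection{Optimality}

Call a pair $(F,H)$ {\it regular} if $F$ has a density with a positive non-increasing $\psi$ and is centrally separable from $H$.

\begin{theorem}[lower bound under central separability]\label{thm.lower}
Let $0\le\pi<1/2$.
\begin{itemize}
\item[(a)] If $\pi>0$, there are two regular pairs with the same mixture \eqref{FH} whose shapes are at distance at least $\pi/3$.
\item[(b)] If $n\ge p^2$, every estimator has error at least $c(\pi+p/\sqrt n)$ with probability at least $1/4$ under some regular pair.
\end{itemize}
\end{theorem}

Part (a) is compatible with Theorem~6 of Hung, Huang and Eguchi (2022), which places the true shape among the solutions of the estimating equations. It shows that no rule for selecting a solution is consistent for all regular pairs. SPPCA may be asymptotically unbiased for a particular regular pair, which we do not claim for $\hat V$. In the worst case, however, separability gives no gain over Theorem~\ref{thm.main}.

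\section{Contamination up to One Half}

At $\pi=1/2$ the roles of $F$ and $H$ can be exchanged, so $\pi<1/2$ is the largest possible range. To cover it, we first form a list of candidate shapes, one of which is at bounded distance from $V_0$. We then select from the list by a majority vote modelled on the repeated median of Siegel (1982). The list comes from a reduction of the elliptical problem to the Gaussian list-decoding algorithm of Ivkov and Kothari (2022).

\begin{theorem}[the whole range]\label{thm.half}
Fix $\pi_1<1/2$. There is a constant $C_1$ depending only on $\pi_1$, and a universal $k_0$, such that in each case below some estimator has error at most $C_1(\pi+p/\sqrt n)$ with probability at least $0.9$, for all $F$, all $H$ and all $\pi\le\pi_1$.
\begin{itemize}
\item[(a)] $n\ge C_1p^2$, with no limit on computation.
\item[(b)] $n\ge C_1p^{k_0}$, in polynomial time.
\end{itemize}
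\end{theorem}

In (b), as in the algorithm of Ivkov and Kothari, the time also depends polynomially on the bit sizes of the data and of $V_0$.

One would like the sample size of (a) together with the running time of (b). This fails in the statistical query (SQ) model. An SQ algorithm with tolerance $\tau$ sees the distribution only through expectations of adaptively chosen functions $\phi:\mathbb{R}^p\to[-1,1]$, each reported with an arbitrary error of size at most $\tau$. Such accuracy corresponds to a sample of size about $\tau^{-2}$.

\begin{theorem}[SQ lower bound]\label{thm.sq}
Fix $\pi\in[1/3,1/2)$, $L>0$ and $\nu\in(0,1/2)$. There is a constant $C_L$ such that the following holds for all large $p$. If an SQ algorithm with tolerance $\tau\ge C_Lp^{-3/2+3\nu}$ has error at most $L$ with probability at least $2/3$, for all Gaussian $F$ and all $H$, then it needs at least $\exp(p^\nu)$ queries.
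\end{theorem}

In this model, even a bounded error thus costs about $p^3$ observations. The proof applies the hidden-direction method of Diakonikolas, Kane and Stewart (2017).

\section{Discussions}

Theorems~\ref{thm.main}--\ref{thm.half} determine the minimax rate of shape estimation under Huber's model for $\pi$ bounded away from $1/2$, and show that it can be attained in polynomial time. Three limitations remain. First, we have not found the largest $\pi$ for which $n\asymp p^2$ is enough for a polynomial-time method. Our $\pi_0$ is a small constant, while Theorem~\ref{thm.sq} points to a barrier at or below $1/3$. Second, the Frobenius loss forces $n\gtrsim p^2$, and we do not reach the operator norm rate $\pi+\sqrt{p/n}$ of Chen, Gao and Ren (2018) for smaller samples. Third, the constants and exponents have not been optimized, and we make no claim about numerical performance.

\appendix
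\section*{Appendix}

We write $\|\cdot\|_k$ for the norm of $L^k(\sigma)$. Let $\cC$ be the class of cones $\{y:y^\top Sy>0\}$ with $S$ symmetric. Besides textbook inequalities, we use three facts (Boucheron, Lugosi and Massart, 2013, Chapters 11--13; Ledoux and Talagrand, 1991, Theorem 4.12).
\begin{itemize}
\item[(F1)] The class $\cC$ has VC dimension at most $D+1$. Hence the largest difference over $\cC$ between a law and the empirical law of $m$ iid draws has mean at most $Cp/\sqrt m$. It exceeds its mean by $x$ with probability at most $e^{-2mx^2}$.
\item[(F2)] For independent random signs $e_i$, $1$-Lipschitz maps $\varphi_i$ with $\varphi_i(0)=0$, and a bounded set $T\subset\mathbb{R}^m$, we have $E\sup_{t\in T}|\sum e_i\varphi_i(t_i)|\le2E\sup_{t\in T}|\sum e_it_i|$.
\item[(F3)] (Bousquet's inequality.) Let $Z=\sup_f\sum_{i\le m}f(\xi_i)$ with $\xi_i$ iid, $Ef=0$, $f\le1$ and $Ef^2\le v$. Then $\log Ee^{x(Z-EZ)}\le(2EZ+mv)(e^x-1-x)$ for $x\ge0$. No lower bound on $f$ enters.
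\end{itemize}

\subsection*{A.1\quad Moments and local expansion}

The density of $P_\Theta$ with respect to $\sigma$ is $f_\Theta(u)=\det(I-\Theta)^{1/2}(1-u^\top\Theta u)^{-p/2}$. Put $\bar q(B)=\int q\,dQ_B$. For small $A\in\cT$, Taylor expansion gives
\begin{equation}\label{chart}
e^A\propto(I-\Theta)^{-1},\qquad\text{where } \Theta=I-pe^{-A}/\tr e^{-A}\in\cT \text{ and } |\Theta-A|\le C|A|^2 .
\end{equation}

\begin{lemma}\label{lem.moments}
There are universal $c_0\in(0,1/8]$ and $c_1>0$ such that the following hold for $A\in\cT$ and every positive definite $B$.
\begin{itemize}
\item[(a)] $\|\ip{A}{q}\|_2=|A|$, and $\|\ip{A}{q}\|_k\le Ck|A|$ for $k\ge1$.
\item[(b)] If $\Theta,\Theta'\in\cT$ have $|\Theta|,|\Theta'|\le c_0$, then
\[\|f_\Theta-f_{\Theta'}-\beta\ip{\Theta-\Theta'}{q}\|_2\le C\max(|\Theta|,|\Theta'|)\,|\Theta-\Theta'|.\]
In particular, $\|f_\Theta-f_{\Theta'}\|_2\le C|\Theta-\Theta'|$.
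\item[(c)] $\int\ip{A}{q}^2dQ_B\le C(1+|\bar q(B)|)^2|A|^2$.
\item[(d)] $|\bar q(B)|\ge\frac14\min\{\Delta(B,I),c_1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $g\sim N(0,I)$ and $u=g/|g|$. Since $|g|$ and $u$ are independent, $E(u^\top Au)^2=2|A|^2/\{p(p+2)\}$ and $E(g^\top Ag\mid u)=p\,u^\top Au$. Now use $c_p\le p$, Jensen's inequality, and the bound $Ck|A|$ on the $L^k$ norm of the centered form $g^\top Ag$.

(b) As $\tr\Theta=0$, we have $|\log f_\Theta|\le|\Theta|^2+p|u^\top\Theta u|$. By (a) and the exponential series, $\|f_\Theta-1\|_4\le C|\Theta|$ for small $c_0$. The derivative of $f_\Theta$ in the direction $A$ is
\[
f_\Theta\left[\frac{\beta\ip{A}{q}}{1-u^\top\Theta u}-\frac12\tr\{(I-\Theta)^{-1}\Theta A\}\right].
\]
The bracket differs from $\beta\ip{A}{q}$ by at most $C|\Theta|(|\ip{A}{q}|+|A|)$. So the derivative is within $C|\Theta||A|$ of $\beta\ip{A}{q}$ in $L^2(\sigma)$. Integrate along the segment from $\Theta'$ to $\Theta$.

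(c) Normalize $\tr B=p$. Put $b=\|B\|$, $x=B^{1/2}g$, $u=x/|x|$ and $W=|x|^2/p$, so that $EW=1$. For a leading unit eigenvector $v$ of $B$, the Cauchy--Schwarz inequality gives
\[
pE(v^\top u)^2=bE\{(v^\top g)^2/W\}\ge b(E|v^\top g|)^2\ge b/2 .
\]
Since $pE\,uu^\top=I+2\beta\bar q(B)$, it follows that $b\le4(1+|\bar q(B)|)$. If $b>p/10$, the claim follows from $|q|\le p$.

Suppose that $b\le p/10$, and let $b_j$ be the eigenvalues of $B$. By concavity, $\log(1+2tb_j/p)\ge10(b_j/p)\log(1+t/5)$ for $t\ge0$. Thus $Ee^{-tW}\le(1+t/5)^{-5}$, and $EW^{-4}=\frac16\int_0^\infty t^3Ee^{-tW}dt\le C$. The gradient of $\ip{A}{q(u)}$ with respect to $g$ has squared norm at most $4b|Ax|^2/W^2$. The Gaussian Poincar\'e inequality gives
\[
{\rm var}\ip{A}{q(u)}\le4b(E|Ax|^4)^{1/2}(EW^{-4})^{1/2}\le Cb\tr(A^2B)\le Cb^2|A|^2 .
\]
Adding the squared mean proves (c).

(d) Write $B\propto e^{tA}$ with $A\in\cT$, $|A|=1$ and $t=\Delta(B,I)$. Then
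\[
\ip{A}{\bar q(e^{tA})}=c_p\,E\,\frac{d}{dt}\log(g^\top e^{tA}g),
\]
which is non-decreasing in $t$ because $\log(g^\top e^{tA}g)$ is convex. For small $t$, (b) and \eqref{chart} show that it is at least $\beta t-Ct^2\ge t/4$.
\end{proof}

\subsection*{A.2\quad The pilot estimator}

\begin{lemma}\label{lem.pilot}
For every sufficiently small $\omega$ there is $\eta>0$ with the following property. Suppose that the empirical law of $Y_1,\dots,Y_m$ is within $\eta/200$ of $Q_{V_0}$ on every set in $\cC$. Then Algorithm 1 stops within $1+16p^2\omega^{-2}\log\kappa$ rounds, and $\Delta(V_1,V_0)\le8\omega$.
\end{lemma}

\begin{proof}
Consider a round with current matrix $V$, and put $B=V^{-1/2}V_0V^{-1/2}$. Let $x=q(u)$ with $u\sim Q_B$, and let $E_m$ denote the average over $x_1,\dots,x_m$. By Lemma~\ref{lem.moments}(c), $E\ip{a}{x}^2\le\tau^2$ for all unit $a$, where $\tau=C(1+|\bar q(B)|)\ge1$. Each event $\{\ip{a}{x_i}>y\}$ says that $Y_i$ lies in a certain set of $\cC$. So its frequency is within $\eta/200$ of $P(\ip{a}{x}>y)$.

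{\it The value of the program.} We use the Gaussian rounding argument of Depersin and Lecu\'e (2022). Put $T^2=200\tau^2/\eta$. For $|\xi|\le2$, integration of the tail frequencies gives
\[
E_m\min(\ip{\xi}{x}^2,T^2)\le4\tau^2+2T^2\eta/200=6\tau^2 .
\]
Let $M\succeq0$ have trace one, and let $\xi\sim N(0,M)$. For each $i$, with probability at least $1/2$, both $|\xi|\le2$ and $\ip{\xi}{x_i}^2\ge0.09\ip{x_i}{Mx_i}$. Hence
\[
E_m\min(\ip{x}{Mx},T^2)\le23\cdot6\tau^2=138\tau^2 .
\]
The weights $v_i=1\{\ip{x_i}{Mx_i}\le T^2\}$ are therefore feasible, and $m^{-1}\sum v_i\ip{x_i}{Mx_i}\le138\tau^2$. By the minimax theorem, a single feasible $v$ satisfies this bound for all $M$. The computed weights thus satisfy $\|m^{-1}\sum v_ix_i^{\otimes2}\|\le139\tau^2$.

{\it The gradient.} Let $\chi$ be the projection onto $[-T,T]$, so that $|y-\chi(y)|\le y^2/T$. Fix a unit $a$. In $\ip{a}{\hat q}$, we replace $\ip{a}{x_i}$ by $\chi(\ip{a}{x_i})$, then $v_i$ by $1$, then $E_m$ by $E$, and finally remove $\chi$. This gives
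\[
|\ip{a}{\hat q-\bar q(B)}|\le139\tau^2/T+\eta T+\eta T/100+\tau^2/T\le C\sqrt\eta\,\tau .
\]
Take $\omega\le1$, and choose $\eta$ so that the right side is at most $(\omega/8)(1+|\bar q(B)|)$. Then $|\hat q-\bar q(B)|\le(\omega/7)(1+|\hat q|)$. If the algorithm stops, then $|\bar q(B)|\le2\omega$, and Lemma~\ref{lem.moments}(d) gives $\Delta(V,V_0)\le8\omega$ provided that $8\omega<c_1$. Otherwise $A=\hat q/|\hat q|$ satisfies $\ip{A}{\bar q(B)}\ge\omega/2$.

{\it Termination.} All iterates have determinant one. Normalize $V_0$ likewise, and define
\[
L(V)=p\int\log\frac{y^\top V^{-1}y}{y^\top V_0^{-1}y}\,dQ_{V_0}(y).
\]
This is twice the Kullback--Leibler divergence between $Q_{V_0}$ and $Q_V$. So $L\ge0$, and $L(I)\le p\log\kappa$. With $h=\omega/(4p)$, we have $e^{-hA}\preceq I-hA+h^2I$. An update therefore changes $L$ by
\[
pE\log(u^\top e^{-hA}u)\le-2\beta h\ip{A}{\bar q(B)}+ph^2\le-\omega^2/(16p).\qedhere
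\]
\end{proof}

\subsection*{A.3\quad A uniform bound over the weights}

Put $z(u)=(1,q(u))\in\mathbb{R}^{D+1}$ and $\cM=\{M\succeq0:\tr M\le1\}$.

\begin{lemma}\label{lem.uniform}
Let $\hat P$ be the empirical law of $m$ iid draws $u_i$ from $(1-\varepsilon)P_*+\varepsilon H'$, where $P_*=P_{\Theta_*}$ and $|\Theta_*|\le c_0$. Let $\sqrt{D/m}\le r\le1$ and $\rho=C(\varepsilon+r)$, with $C\ge1$ sufficiently large. With probability at least $1-3e^{-mr^2}$, for all $M\in\cM$,
\begin{equation}\label{uniform}
\Big|\int w_M\,d(\hat P-P_*)\Big|\le\rho,\qquad\int w_M\,z^{\otimes2}\,d(\hat P-P_*)\succeq-\rho I .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_i$ be the indicator that $u_i$ was drawn from $P_*$. Write $E_m$ for the average over the pairs $(u_i,\ell_i)$, and put $q_i=q(u_i)$. We first show that every function $h(u,\ell)$ with $Eh^2\le C$ satisfies
\begin{equation}\label{rad}
E\sup_{M\in\cM}|(E_m-E)(hw_M)|\le C\sqrt{D/m}.
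\end{equation}
For random signs $e_i$, let $R_j=\sup_{|\xi|\le j}|\sum_ie_ih_i(\cos\ip{\xi}{q_i}-1)|$. Apply (F2) with $\varphi_i(y)=h_i\{\cos(y/h_i)-1\}$, omitting terms with $h_i=0$. This gives
\[
ER_j\le2jE\Big|\sum_i e_ih_iq_i\Big|\le Cj\sqrt{mD}.
\]
Now $w_M(u)=E_\xi\cos\ip{\xi}{q(u)}$ for $\xi\sim N(0,2M)$. Since $E|\xi|^4\le12$, we have $P(|\xi|\ge j-1)\le Cj^{-4}$ for $j\ge1$, uniformly on $\cM$. Hence
\[
\sup_{M\in\cM}\Big|\sum_ie_ih_iw_M(u_i)\Big|\le\Big|\sum_ie_ih_i\Big|+C\sum_{j\ge1}j^{-4}R_j ,
\]
and \eqref{rad} follows by symmetrization.

By \eqref{rad} and the bounded differences inequality, with probability at least $1-2e^{-mr^2}$,
\begin{equation}\label{bounded}
\sup_{M\in\cM}|(E_m-E)(\ell w_M)|\le Cr,\qquad E_m(1-\ell)\le\varepsilon+r .
\end{equation}
This gives the first half of \eqref{uniform}.

For $b\in\mathbb{R}^{D+1}$ with $|b|\le2$, put $h_b=\ell\ip{b}{z}^2$ and $Z_b=m\sup_{M\in\cM}(E-E_m)(h_bw_M)$. Lemma~\ref{lem.moments}(a,b) gives $Eh_b^2\le C$, so $EZ_b\le Cmr$ by \eqref{rad}. Because $h_bw_M\ge0$, the centered summands of $Z_b$ are at most $Eh_b\le C$. Their variances are also at most $C$. After rescaling, (F3) gives $Ee^{rZ_b}\le e^{Cmr^2}$.

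To make this uniform in $b$, we smooth as in Oliveira (2016). Let $\mu$ be uniform on the ball $|b|\le2$. By Markov's inequality, with probability at least $1-e^{-mr^2}$ we have $\int e^{rZ_b}d\mu\le e^{Cmr^2}$. For a unit vector $a$, let $\mu_a$ be uniform on the unit ball centered at $a$. Then $d\mu_a/d\mu\le2^{D+1}$, and Jensen's inequality gives, for all $a$ at once,
\[
r\int Z_b\,d\mu_a\le(D+1)\log2+Cmr^2\le Cmr^2 .
\]
Since $|z|^2=D+1$, we have $\int\ip{b}{z}^2d\mu_a=\ip{a}{z}^2+(D+1)/(D+3)$. Together with \eqref{bounded}, this yields $(E-E_m)(\ell w_M\ip{a}{z}^2)\le Cr$ for all $a$ and $M$. The outliers contribute non-negative terms, so
\[
\int w_M\ip{a}{z}^2d\hat P\ge(1-\varepsilon)\int w_M\ip{a}{z}^2dP_*-Cr\ge\int w_M\ip{a}{z}^2dP_*-\rho.\qedhere
\]
\end{proof}

\subsection*{A.4\quad Proof of Theorem~\ref{thm.main}}

The constants are chosen in this order: $K$, then a small $\gamma$ and $\omega$, then $\eta$ from Lemma~\ref{lem.pilot}, then $\pi_0$. We require $2\delta_0\le c_0$ and $K\delta_0\le1$.

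By \eqref{directions} and (F1), the hypothesis of Lemma~\ref{lem.pilot} holds with probability at least $1-e^{-cm}$. On this event, \eqref{chart} gives $V_1^{-1/2}V_0V_1^{-1/2}\propto(I-\Theta_*)^{-1}$ with $|\Theta_*|\le16\omega=\delta_0$. Condition on $V_1$, which is independent of the second block of differences, and apply Lemma~\ref{lem.uniform} with $r^2=(p^2+t)/m$. Step~2 of Algorithm~2 runs for at most $1+D^2\sqrt m$ iterations per round and keeps $M\in\cM$. By Remark~\ref{rmk.mc}, all evaluations are accurate to $m^{-1/2}\le\rho$ with probability at least $1-e^{-cm}$. The total failure probability is at most $e^{-t}$, and the operation count follows. The rest of the argument is deterministic.

All iterates satisfy $|\Theta_j|\le\sum_i\delta_i\le2\delta_0$. We claim that for $j<J$,
\begin{equation}\label{halving}
|\Theta_j-\Theta_*|\le\delta_j\ \text{ and }\ \rho\le\gamma\delta_j\quad\Longrightarrow\quad|\Theta_{j+1}-\Theta_*|\le\delta_{j+1}.
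\end{equation}
Write $\delta=\delta_j$, $\Theta=\Theta_j$ and $f=f_{\Theta_*}-f_\Theta$. By Lemma~\ref{lem.moments}(a,b) and the spectral decomposition of $M$,
\begin{equation}\label{small}
\|f\|_2\le C\delta,\qquad\|1-w_M\|_2\le\|\ip{q}{Mq}\|_2\le C\tr M .
\end{equation}

{\it The trace of $M$ stays small.} Define $\Phi(M)=\int(1-w_M)\,d(\hat P-P_\Theta)$, so that $\Phi(0)=0$. Consider an update by $ha^{\otimes2}$, where $h=\lambda/D^2$. If $K\ge4$, the exact $G(M)$ satisfies $\ip{a}{G(M)a}\ge\lambda-m^{-1/2}\ge3\lambda/4$. Since $y-y^2/2\le1-e^{-y}\le y$ for $y\ge0$ and $\ip{a}{q}^2\le D$, the update raises $\Phi$ by at least
\[
h\ip{a}{G(M)a}-h^2D^2/2\ge h\lambda/4 .
\]
Hence $\Phi(M)\ge(K\delta/4)\tr M$ throughout Step 2. On the other hand, \eqref{uniform} and \eqref{small} give
\[
\Phi(M)=-\int w_M\,d(\hat P-P_*)+\int(1-w_M)f\,d\sigma\le\rho+C_2\delta\tr M
\]
with $C_2$ universal. Taking $K=4C_2+4$, we obtain $\tr M\le\rho/\delta\le\gamma<1/2$. Step 2 must therefore end by the eigenvalue condition, and the final $M$ satisfies $G(M)\preceq2\lambda I$.

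{\it The outliers have little effect.} For this $M$, the matrix
\[
N=\int w_Mz^{\otimes2}d(\hat P-P_*)+\rho I
\]
is positive semidefinite by \eqref{uniform}, and its first diagonal entry is at most $2\rho$. For a unit $a\in\cT$, its quadratic form at $(0,a)$ equals
\[
\ip{a}{G(M)a}-\int w_M\ip{a}{q}^2f\,d\sigma+\rho\le C\delta .
\]
The Cauchy--Schwarz inequality for $N$, applied to $(1,0)$ and $(0,a)$, gives
\begin{equation}\label{outlier}
\Big|\int w_M\,q\,d(\hat P-P_*)\Big|\le C\sqrt{\rho\delta}\le C\sqrt\gamma\,\delta .
\end{equation}

{\it The inliers give the correction.} Put $A=\Theta_*-\Theta$. By Lemma~\ref{lem.moments}(a,b), \eqref{small} and H\"older's inequality, for every unit $a$,
\[
\Big|\int w_M\ip{a}{q}f\,d\sigma-\beta\ip{a}{A}\Big|\le C\delta_0\delta+\|1-w_M\|_2\,\|\ip{a}{q}\|_4\,\|\ip{A}{q}\|_4\le C(\delta_0+\gamma)\delta .
\]
Adding \eqref{outlier} and the evaluation error, we find $|s(M)/\beta-A|\le C(\sqrt\gamma+\delta_0)\delta$. This is at most $\delta/2$ when $\gamma$ and $\omega$ are small. Projection onto a ball containing $A$ cannot increase the distance to $A$. This proves \eqref{halving}.

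Let $j_*$ be the first $j\le J$ with $\gamma\delta_j<\rho$. It exists because $\delta_J<m^{-1/2}\le\rho$. By induction, $|\Theta_{j_*}-\Theta_*|\le\delta_{j_*}$. The later steps have total length at most $2\delta_{j_*}$, so $|\Theta_J-\Theta_*|\le3\rho/\gamma$. Finally, $(I-\Theta_*)^{-1/2}(I-\Theta_J)(I-\Theta_*)^{-1/2}=I+S$ with $|S|\le2|\Theta_J-\Theta_*|\le1/2$. Therefore $\Delta(\hat V,V_0)\le2|S|\le C(\varepsilon+r)$.\qed

\subsection*{A.5\quad Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor.pca}]
We have $e^{-\Delta}V_0\preceq\hat V\preceq e^\Delta V_0$, which gives the eigenvalue bound. For the eigenvectors we use a standard relative perturbation argument (Li, 1998). Write $\hat V-V_0=V_0^{1/2}S\hat V^{1/2}$, where $S=T-(T^\top)^{-1}$ and $T=V_0^{-1/2}\hat V^{1/2}$. If $e^{a_i}$ are the eigenvalues of $TT^\top$, the singular values of $S$ are $2\sinh(|a_i|/2)$. Thus $|S|\le2\Delta$. For eigenvectors $\gamma_i$ of $V_0$ and $\hat\gamma_j$ of $\hat V$,
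\[
(\hat\lambda_j-\lambda_i)\gamma_i^\top\hat\gamma_j=(\lambda_i\hat\lambda_j)^{1/2}\gamma_i^\top S\hat\gamma_j .
\]
For $i\le k<j$ we have $(\lambda_i-\hat\lambda_j)/(\lambda_i\hat\lambda_j)^{1/2}\ge\log(\lambda_i/\hat\lambda_j)\ge g_k/2$. Summing the squares over these pairs finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.gauss}]
Put $e=\pi+\{(p^2+t)/n\}^{1/2}$, which we may assume is small. Compute $\hat V$ from half of the sample. Then $\Sigma=s\hat V^{1/2}\exp(A)\hat V^{1/2}$ for some $s>0$ and $A\in\cT$ with $|A|\le Ce$. For differences $Y$ from the other half, Pinsker's inequality shows that the law of $Y^\top\hat V^{-1}Y/2$ is within $Ce$ of that of $s\chi^2_p$ in total variation. By the Dvoretzky--Kiefer--Wolfowitz inequality, with the required probability the sample median of these values is a quantile of $s\chi_p^2$ of order within $Ce$ of $1/2$.

Divide this median by the median of $\chi_p^2$ to get $\hat s$. The density of $\log\chi_p^2$ is log-concave with variance at most $C/p$, so it is at least $c\sqrt p$ between its quartiles. Hence $|\log(\hat s/s)|\le Ce/\sqrt p$. For $\hat\Sigma=\hat s\hat V$ we obtain
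\[
|\log(\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2})|\le|A|+\sqrt p\,|\log(\hat s/s)|\le Ce .
\]
Both claims follow, the second by Pinsker's inequality.
\end{proof}

\subsection*{A.6\quad Proof of Theorem~\ref{thm.lower}}

(a) We adapt the two-point construction of Chen, Gao and Ren (2018). Put $h=\pi/3$, $V=I$ and $V'={\rm diag}(e^h,e^{-h},1,\dots,1)$, so that $\Delta(V,V')=\sqrt2h$. By Pinsker's inequality, $N(0,V)$ and $N(0,V')$ are within $h$ in total variation. Let $f$ and $f'$ be the centered elliptical densities with these scatter matrices and $\psi(y)\propto\exp\{-\max(y,y_0)/2\}$. For small $y_0>0$, each is within $h$ of the corresponding Gaussian. Their total variation distance $d$ is then at most $\pi$. Also $f=f'$ near the origin, because $\det V=\det V'$.

Let $H_0$ be a point mass away from the origin, and define
\[
\pi H=(1-\pi)(f'-f)_+\,dx+\{\pi-(1-\pi)d\}H_0 .
\]
Define $H'$ by exchanging $f$ and $f'$. Both are probability measures that vanish near the origin, so both pairs are regular. Both mixtures equal $(1-\pi)\max(f,f')\,dx+\{\pi-(1-\pi)d\}H_0$.

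(b) Part (a) gives an error of at least $\pi/6$ with probability at least $1/2$. For the other term, put $\varrho^2=D/(4n)$. By a volume argument, there are $2^D$ points $A_k\in\cT$ with $|A_k|\le\varrho$ and mutual distances at least $\varrho/2$. Take $F_k=N(0,e^{A_k})$ and $H=H_0$. We have $\Delta(e^{A_k},e^{A_l})\ge|A_k-A_l|$ (Bhatia, 2007, Theorem 6.1.4). The Kullback--Leibler divergence of the $k$th sample law from the one with $A=0$ is at most $n\varrho^2/2=D/8$. By Fano's inequality, for some $k$ the error is at least $\varrho/4$ with probability at least $1-(D/8+\log2)/(D\log2)>1/4$. Since $D\ge p^2/2$, the larger of the two bounds proves (b).\qed

\subsection*{A.7\quad Proof of Theorem~\ref{thm.half}}

We use two published algorithms for part (b).
\begin{itemize}
\item[(F4)] (Diakonikolas, Tzamos and Kane, 2023, Theorem 1.5.) Given $m'$ nonzero points $y_i\in\mathbb{R}^p$, a polynomial-time algorithm returns, with high probability, one of two objects. The first is an invertible $T$ such that the directions $u_i$ of $Ty_i$ satisfy $(p/m')\sum u_iu_i^\top\preceq2I$. The second is a proper subspace $\mathcal W$ containing more than $(m'/p)\dim\mathcal W$ of the points. The output can be checked, so repetition makes the failure probability negligible.
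\item[(F5)] (Ivkov and Kothari, 2022, main theorem.) For each $\alpha>0$ there are constants $k_\alpha,L_\alpha$ and a polynomial-time algorithm as follows. Its input is an iid $N(0,B)$ sample of size $m\ge p^{k_\alpha}$ in which any $(1-\alpha)m$ points have been replaced arbitrarily. Its output is a list of size bounded in terms of $\alpha$. With probability at least $0.99$, the list contains $\hat B$ with $B/L_\alpha\preceq\hat B\preceq L_\alpha B$ and $|B^{-1/2}\hat BB^{-1/2}-I|\le L_\alpha$.
\end{itemize}
Split the sample into four parts of nearly equal size, one for each step below. Call an observation clean if it comes from $F$, and a difference clean if both of its terms do. Each statement made with high probability (whp) fails with probability at most $0.001$ when $C_1$ is large.

{\it Step 1: removing large eigenvalues.} Form $m$ independent differences. Whp at least $0.24m$ are clean. Almost surely, every proper subspace contains fewer than $p$ clean differences. Apply (F4) to the distinct nonzero differences. Whenever it returns a subspace, delete the points in it and repeat. During the first $5p$ rounds at most $5p^2\le0.04m$ clean points are lost. So at least $m/5$ points remain, and each deletion removes more than $m/(5p)$ points. Hence a matrix $T$ is returned within $5p$ rounds.

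Let $B\propto TV_0T^\top$ have trace $p$, and let $v$ be a unit eigenvector for its largest eigenvalue $b$. In the notation of Lemma~\ref{lem.moments}(c),
\[
Q_B\{p(v^\top u)^2>b/40\}\ge P(|v^\top g|>1/2)-P(W>10)\ge1/2 .
\]
This event corresponds to a set in $\cC$. By (F1), whp at least $40\%$ of the clean differences satisfy it, and so at least $0.05m$ of the remaining points do. Therefore $0.05m\cdot b/40\le2m$, that is, $b\le1600$.

{\it Step 2: forming a list.} Take $m$ new differences, and multiply the direction of each $TY_i$ by an independent $\chi_p$ variable. For a clean difference, the direction is $u=B^{1/2}U/|B^{1/2}U|$ with $U$ uniform. An $N(0,B)$ vector has the same law of direction, and given $u$ its length is distributed as $\sqrt s\,\chi_p$ with $s=U^\top BU$.

Here $Es=1$, $s\le b$ and ${\rm var}(s)\le2b/p$. The first two facts give $P(s\ge1/2)\ge1/(2b)$. With Chebyshev's inequality, we get $|\log s|\le C/\sqrt p$ with probability at least $1/(4b)$. For such $s$, the Hellinger affinity of $\chi_p$ and $\sqrt s\chi_p$ is $\{\cosh(\frac12\log s)\}^{-p/2}\ge c$. One minus the total variation distance is at least half the squared affinity. Since a difference is clean with probability at least $1/4$, the law of the new points is within $1-2\alpha$ of $N(0,B)$ in total variation, for a universal $\alpha>0$.

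Under a maximal coupling, whp at least $\alpha m$ of the points agree with an iid $N(0,B)$ sample. Apply (F5), discard singular matrices, and undo $T$. We obtain a list $\mathcal L$ containing a shape $V_*$ with $\Delta(V_*,V_0)\le L_0$, where $L_0$ is universal.

For part (a), omit Steps 1 and 2, and let $\mathcal L$ be a countable dense set of shapes, with $L_0=1$.

{\it Step 3: selection.} Let the third part have $k$ observations, and put $\zeta=1/2-\pi_1$ and $\theta=\zeta^2/100$. Call a cone $A$ {\it popular} if more than $k/2$ indices $i$ each have more than $k/2$ indices $j$ with $X_i-X_j\in A$. Two disjoint cones cannot both be popular.

Whp there are $k'\ge(1+\zeta)k/2$ clean observations. The proportion of ordered clean pairs with difference in $A$ is an average, over permutations, of frequencies among $\lfloor k'/2\rfloor$ independent differences. By (F1) and Jensen's inequality, whp it is within $\theta/2$ of $Q_{V_0}(A)$ for all $A\in\cC$. Suppose that $Q_{V_0}(A)\ge1-\theta/2$. By Markov's inequality, at least $(1-\sqrt\theta)k'$ clean indices each have at least $(1-\sqrt\theta)(k'-1)$ partners with difference in $A$. Both numbers exceed $k/2$, so $A$ is popular.

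For shapes of determinant one, put $A(V,V')=\{y:y^\top V^{-1}y<y^\top V'^{-1}y\}\in\cC$. Let $e^{a_i}$ be the eigenvalues of $V^{1/2}V'^{-1}V^{1/2}$, so that $\sum a_i=0$. For independent standard normal $g_i$,
\[
1-Q_V\{A(V,V')\}\le E\,e^{-\frac14\sum(e^{a_i}-1)g_i^2}=\prod_i\cosh(a_i/2)^{-1/2}\le\{1+\Delta(V,V')^2/8\}^{-1/2}.
\]
Next let $e^{b_i}$ be the eigenvalues of $V_*^{-1}V_0$, so that $\sum b_i=0$ and $\sum b_i^2\le L_0^2$. Under $N(0,V_0)$, the log-likelihood ratio of $N(0,V_0)$ to $N(0,V_*)$ is distributed as $\frac12\sum(e^{b_i}-1)g_i^2$, which has second moment at most $C$. Hence $Q_{V_0}(A)\le C/y^2+e^yQ_{V_*}(A)$ for every cone $A$ and every $y>0$.

These two bounds give a constant $L_1$, depending only on $\pi_1$, such that $A(V_*,V')$ is popular whenever $\Delta(V_*,V')\ge L_1$. Let $\widetilde V$ be the first $V\in\mathcal L$ such that $A(V,V')$ is popular for all $V'\in\mathcal L$ with $\Delta(V,V')\ge L_1$. It exists, since $V_*$ qualifies. The cones $A(\widetilde V,V_*)$ and $A(V_*,\widetilde V)$ are disjoint, so $\Delta(\widetilde V,V_*)<L_1$. Thus $\Delta(\widetilde V,V_0)\le L_2=L_0+L_1$.

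{\it Step 4: refinement.} Whiten the last part by $\widetilde V$, which makes $\kappa\le e^{2L_2}$. Run Algorithms 1--2, abort at the operation bound of Theorem~\ref{thm.main}, and undo the whitening. Return the result if it exists and is within $L_2+1$ of $\widetilde V$. Otherwise return $\widetilde V$. In either case the error is at most $2L_2+1$.

There is a universal $\pi_2\in(0,\pi_0]$ such that, for $\pi\le\pi_2$, the bound of Theorem~\ref{thm.main} with $t=5$ is at most $1$. In that case the result is returned, and it has error at most $C(\pi+p/\sqrt n)$. For $\pi>\pi_2$, the error is at most $(2L_2+1)\pi/\pi_2$. The failure probabilities sum to less than $0.1$.\qed

\subsection*{A.8\quad Proof of Theorem~\ref{thm.sq}}

Let $\xi$ equal $0$ with probability $2/3$ and $\pm\sqrt3$ with probability $1/6$ each. Its first five moments are those of $N(0,1)$. The same holds for $\sqrt{1-s^2}\,\xi+sg$, where $g\sim N(0,1)$ is independent and $0<s<1$. This variable has a bounded density ratio with respect to $N(0,1)$. In normalized Hermite polynomials, the ratio is $1+\sum_{j\ge6}a_jh_j$ with $\chi=\sum a_j^2<\infty$.

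For a unit vector $v$, let $P_v$ have this law along $v$ and be independent standard normal on $v^\perp$. It contains $N(0,V_v)$ with weight $2/3$, where $V_v=I-(1-s^2)vv^\top$. So it has the form \eqref{FH}. Choose $s$, depending only on $L$, so that $\Delta(V_v,I)>2L$. With respect to $P_0=N(0,I)$, the densities $f_v$ of $P_v$ satisfy
\[
\Big|\int(f_v-1)(f_{v'}-1)\,dP_0\Big|=\Big|\sum_{j\ge6}a_j^2(v^\top v')^j\Big|\le\chi|v^\top v'|^6 .
\]

For large $p$, a random choice gives $N=\lceil\exp(p^{2\nu}/5)\rceil$ unit vectors with pairwise inner products at most $\varrho=p^{\nu-1/2}$ in absolute value. Suppose that $|\int\phi\,d(P_v-P_0)|>\tau$ for $k$ of them. Summing with the appropriate signs and using the Cauchy--Schwarz inequality gives $k^2\tau^2\le k\chi+k^2\varrho^6\chi$. If $\tau^2\ge2\chi\varrho^6$, then $k\le\varrho^{-6}\le p^3$. Take $C_L=\sqrt{2\chi}$.

Answer every query by its expectation under $P_0$, which is itself of the form \eqref{FH} with shape $I$. The output is then within $L$ of $I$ with probability at least $2/3$. With fewer than $\exp(p^\nu)$ queries, these answers are all valid for $P_v$, except for a fraction $p^3\exp(p^\nu)/N<1/3$ of the vectors $v$. Hence for some $v$, an oracle for $P_v$ that gives these answers whenever they are valid leads to an error above $L$ with probability greater than $1/3$.\qed

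\section*{References}
\begin{description}
\item Bhatia, R. (2007). {\it Positive Definite Matrices}. Princeton University Press.
\item Boucheron, S., Lugosi, G., and Massart, P. (2013). {\it Concentration Inequalities}. Oxford University Press.
\item Chen, M., Gao, C., and Ren, Z. (2018). Robust covariance and scatter matrix estimation under Huber's contamination model. {\it Annals of Statistics}, 46, 1932--1960.
\item Depersin, J. and Lecu\'e, G. (2022). Robust sub-Gaussian estimation of a mean vector in nearly linear time. {\it Annals of Statistics}, 50, 511--536.
\item Diakonikolas, I., Kamath, G., Kane, D. M., Li, J., Moitra, A., and Stewart, A. (2018). Robustly learning a Gaussian: getting optimal error, efficiently. {\it SODA}. arXiv:1704.03866.
\item Diakonikolas, I., Kamath, G., Kane, D. M., Li, J., Moitra, A., and Stewart, A. (2019). Robust estimators in high dimensions without the computational intractability. {\it SIAM Journal on Computing}, 48, 742--864.
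\item Diakonikolas, I., Kane, D. M., Pensia, A., and Pittas, T. (2023). Near-optimal algorithms for Gaussians with Huber contamination: mean estimation and linear regression. arXiv:2312.01547.
\item Diakonikolas, I., Kane, D. M., and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. {\it FOCS}.
\item Diakonikolas, I., Tzamos, C., and Kane, D. M. (2023). A strongly polynomial algorithm for approximate Forster transforms and its application to halfspace learning. {\it STOC}. arXiv:2212.03008.
\item D\"umbgen, L. (1998). On Tyler's M-functional of scatter in high dimension. {\it Annals of the Institute of Statistical Mathematics}, 50, 471--491.
\item D\"umbgen, L. and Tyler, D. E. (2005). On the breakdown properties of some multivariate M-functionals. {\it Scandinavian Journal of Statistics}, 32, 247--264.
\item Franks, C. and Moitra, A. (2020). Rigorous guarantees for Tyler's M-estimator via quantum expansion. arXiv:2002.00071.
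\item Hung, H., Huang, S.-Y., and Eguchi, S. (2022). Robust self-tuning semiparametric PCA for contaminated elliptical distribution. arXiv:2206.03662.
\item Ivkov, M. and Kothari, P. K. (2022). List-decodable covariance estimation. {\it STOC}. arXiv:2206.10942.
\item Jain, A., Orlitsky, A., and Ravindrakumar, V. (2022). Robust estimation algorithms don't need to know the corruption level. Preprint.
\item Lau, L. C. and Ramachandran, A. (2025). Optimal bounds for Tyler's M-estimator for elliptical distributions. arXiv:2510.13751.
\item Ledoux, M. and Talagrand, M. (1991). {\it Probability in Banach Spaces}. Springer.
\item Li, R.-C. (1998). Relative perturbation theory: II. Eigenspace and singular subspace variations. {\it SIAM Journal on Matrix Analysis and Applications}, 20, 471--492.
\item Novikov, G. (2025). Nearly optimal robust covariance and scatter matrix estimation beyond Gaussians. arXiv:2502.06564.
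\item Oliveira, R. I. (2016). The lower tail of random quadratic forms with applications to ordinary least squares. {\it Probability Theory and Related Fields}, 166, 1175--1194.
\item Ozminkowski, S., Jiang, H., and Neykov, M. (2026). Statistical guarantees for covariance estimation with adversarial corruption under constraints. arXiv:2610.10840.
\item Prasad, A., Suggala, A. S., Balakrishnan, S., and Ravikumar, P. (2020). Robust estimation via robust gradient estimation. {\it Journal of the Royal Statistical Society, Series B}, 82, 601--627.
\item Siegel, A. F. (1982). Robust regression using repeated medians. {\it Biometrika}, 69, 242--244.
\item Tyler, D. E. (1987). A distribution-free M-estimator of multivariate scatter. {\it Annals of Statistics}, 15, 234--251.
\end{description}

\end{document}
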